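\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\E{\mathbb E}
\def\e{\mathbf e}\def\eps{\varepsilon}\def\Tor{\mathsf T_d}
\def\vx{\mathbf x}\def\va{\mathbf a}\def\vu{\mathbf u}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\fz{\mathfrak z}\def\fk{\mathfrak k}\def\fg{\mathfrak g}
\def\sM{\mathsf M}\def\sC{\mathsf C}\def\sD{\mathsf D}
\def\ev{\operatorname{ev}}
\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}

\title[A central limit theorem for Weyl sums]{A central limit theorem for Weyl sums with arbitrary weights}
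\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyl sums typically have square root size, but their limit law at this scale has been known only in degree two, where it is not Gaussian. We prove that for every $d\ge3$ and arbitrary weights with $|a_n|=1$ the sums
$$
\frac1{\sqrt N}\sum_{n=1}^Na_n\exp\left(2\pi i(x_1n+\ldots+x_dn^d)\right),
$$
with $(x_1,\ldots,x_d)$ uniform in $[0,1)^d$, converge in distribution to the standard complex Gaussian as $N\to\infty$. The theorem extends to sums over primes and other thin sets. We also find the limit law of the discrepancy of polynomial sequences. These results follow from a rigidity theorem for stationary random fields with spectrum on the twisted cubic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

Let $d\ge2$, $\Tor=(\R/\Z)^d$ and $\e(x)=\exp(2\pi ix)$. Given complex weights $\va=(a_1,\ldots,a_N)$ and $\vx\in\Tor$, put
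$$
S_{\va,d}(\vx;N)=\sum_{n=1}^Na_n\e(x_1n+\ldots+x_dn^d),\qquad \|\va\|^2=\sum_{n=1}^N|a_n|^2.
$$
The choice $a_n=1$ gives the classical \emph{Weyl sums} $S_d(\vx;N)$.

The metric theory of these sums asks how they behave for a typical $\vx$. Chen and Shparlinski~\cite{ChSh1} proved the bound $|S_d(\vx;N)|\le N^{1/2+o(1)}$ almost everywhere. In~\cite{ChSh2} they showed that for $\alpha>1/2$ the set where $|S_d(\vx;N)|\ge N^\alpha$ infinitely often has Hausdorff dimension less than $d$, see also~\cite{BCS}, and they pointed out the absence of matching lower bounds on the typical size when $d\ge3$. Chen, Kerr, Maynard and Shparlinski~\cite{CKMS} then found a constant $c>0$ such that, for unimodular weights and almost all $\vx$, one has $|S_{\va,d}(\vx;N)|\ge cN^{1/2}$ infinitely often. Thus $N^{1/2}$ is the right scale, and the basic question is how the sums are distributed at this scale.

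For $d=2$ the answer comes from the modularity of theta functions, through work of Jurkat and van Horne~\cite{JvH}, Marklof~\cite{Mar} and Cellarosi and Marklof~\cite{CeMa}. The limit law exists but is not Gaussian: its tail decays like $R^{-6}$. It is noted in~\cite{CeMa} that no analogue is known in higher degrees. There one expects a Gaussian law; see Vaughan and Wooley~\cite{VaWo} for this expectation in the case of monomials. The method of moments cannot prove it, since the normalised moments of order greater than $d(d+1)$ diverge. The phases are $d$-wise independent, but this alone does not imply a central limit theorem~\cite{BrPr}.

Here we prove the Gaussian law for all $d\ge3$, and show that it does not depend on the weights.

\subsection{Main results}

We let the weights $\va\ne\mathbf 0$ depend on $N$, and call them \emph{spread} if there are $c,C>0$ such that
$$
\limsup_{N\to\infty}\frac1{\|\va\|^2}\sum_{n/N\in J}|a_n|^2\le C|J|^c
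$$
for every interval $J\subseteq[0,1]$. Nothing is assumed about the arguments of the $a_n$. All unimodular weights are spread, and so are the M\"obius function and the indicator functions of the primes and of the squares.

\begin{theorem}\label{thm:clt}
Let $d\ge3$, let the weights be spread, and let $\vx$ be distributed according to an absolutely continuous probability measure on $\Tor$. Then, as $N\to\infty$, the ratio $S_{\va,d}(\vx;N)/\|\va\|$ converges in distribution to the complex Gaussian with density $\pi^{-1}\exp(-|z|^2)$.
\end{theorem}

Since the weights may change with $N$, the convergence is uniform over all unimodular weights. In particular one may fix $x_4,\ldots,x_d$ arbitrarily and average only over $x_1,x_2,x_3$. By the results quoted above, the theorem is false for $d=2$.

\begin{cor}\label{cor:BM}
If $d\ge3$, $|a_n|=1$ and $\vx$ is as in Theorem~\ref{thm:clt}, then the polygonal path taking the value $N^{-1/2}\sum_{n\le k}a_n\e(x_1n+\ldots+x_dn^d)$ at time $k/N$ converges in distribution, in $C([0,1],\C)$, to complex Brownian motion.
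\end{cor}

\begin{cor}\label{cor:mom}
If $d\ge3$, the weights are spread and $0<\rho<2d$, then
$$
\int_{\Tor}|S_{\va,d}(\vx;N)|^\rho\,d\vx=\left(\Gamma(1+\rho/2)+o(1)\right)\|\va\|^\rho.
$$
In particular, the $L^1$ norm of $S_d(\cdot\,;N)$ is asymptotic to $\frac12\sqrt{\pi N}$.
\end{cor}

The next statement shows that for $d\ge3$ the constant $c$ in the lower bound of~\cite{CKMS} can be taken arbitrarily large.

\begin{cor}\label{cor:dense}
Let $d\ge3$ and $|a_n|=1$, and let $N$ run through any given infinite set of positive integers. For almost all $\vx\in\Tor$ the numbers $N^{-1/2}S_{\va,d}(\vx;N)$ are dense in $\C$.
\end{cor}

We also obtain the fluctuations in Weyl's equidistribution theorem. Define the \emph{discrepancy}
$$
D_d(\vx;N)=\sup_{J}\left|\#\{n\le N:~\{x_1n+\ldots+x_dn^d\}\in J\}-|J|N\right|,
$$
where $J$ runs over the subintervals of $[0,1)$. It has the same limit law as for independent uniform points.

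\begin{theorem}\label{thm:disc}
For $d\ge3$ and $y>0$, the Lebesgue measure of the set of $\vx\in\Tor$ with $D_d(\vx;N)>yN^{1/2}$ tends to
$$
2\sum_{k=1}^\infty(4k^2y^2-1)\exp(-2k^2y^2)\qquad\text{as }N\to\infty.
$$
\end{theorem}

Both theorems come from a statement in ergodic theory. Let $V$ be the space of real polynomials of degree at most $3$, and let $\ev_t\in V^*$ be evaluation at $t$. Fix an integer $H\ge1$ and put
$$
\Upsilon=\{h\ev_t:~h\in\Z,\ 1\le|h|\le H,\ 0\le t\le1\}.
$$
This is a finite union of arcs of twisted cubics, and we regard $h$ and $t$ as functions on it. Suppose $V$ acts on a standard probability space $(\Omega,\mu)$ preserving $\mu$, and write $T_xu(\omega)=u(x\omega)$. The \emph{spectral measure} of $u\in L^2(\mu)$ is defined by $\langle T_xu,u\rangle=\int\e(p(x))\,d\sigma_u(p)$.

\begin{definition}
A real function $u\in L^4(\mu)$ is a \emph{wave} if
\begin{itemize}
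\item $\sigma_u$ is carried by $\Upsilon$, and for some $c,C>0$ we have $\sigma_u\{t\in J\}\le C|J|^c$ for all intervals $J$;
\item $\E v^4\le3(\E v^2)^2$ for every real linear combination $v$ of the functions $T_xu$, $x\in V$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:wave}
For every wave $u$, the field $(T_xu)_{x\in V}$ is Gaussian.
\end{theorem}

The closest relative of Theorem~\ref{thm:wave} is the theorem of Foia\c s and Str\u atil\u a~\cite{FoSt}, extended by Parreau~\cite{Par}, which gives Gaussianity of ergodic processes with continuous spectral measure on a Kronecker set or an independent Helson set. Such sets have no additive relations, whereas $\Upsilon$ has many, and our proof is different. It gives no rate of convergence. Hence it does not determine the dimension of the exceptional sets of~\cite{ChSh2}, nor does it treat the monomial sums of~\cite{VaWo}.

\subsection{Outline of the method}

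Assuming that Theorem~\ref{thm:wave} is false, we choose a wave which is as far from Gaussian as possible. Extremality forces the ergodic self-joinings near the diagonal to come from a Lie group, a local form of the simplicity studied by Veech~\cite{Vee} and by del Junco and Rudolph~\cite{dJR}. Following the shearing idea of Ratner~\cite{Rat}, we then watch two nearby orbits drift apart. The drift obeys a transport equation, which we control by arguments in the spirit of compensated compactness~\cite{Tar} and velocity averaging~\cite{GLPS}. An algebraic computation, akin to the vanishing of a prolongation~\cite{Kob}, shows that the drift is linear. This is the step which fails for quadratic phases. It follows that, up to linear changes of variables, there are very few orbit segments, so a typical orbit has many approximate affine symmetries. A version of the commutator argument of Zassenhaus~\cite[Chapter~VIII]{Rag} shows that this is impossible.

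\section{Preliminaries}

\subsection{Notation and conventions}

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$. The norm in $L^2(\mu)$ is $\|\cdot\|$, while $|\cdot|$ denotes Euclidean and operator norms in finite dimension. The open ball with centre $y$ and radius $R$ is $B(y,R)$, and $B_R=B(0,R)$. We write $\fint$ for a mean value and $\|f\|_R^2=\fint_{B_R}|f|^2$.

A \emph{system} is a measure preserving action of $V$ on a standard probability space, and $\cI$ is its invariant $\sigma$-algebra. Ergodicity and joinings always refer to $V$. We identify automorphisms with the operators they induce on $L^2$. A self-joining $\lambda$ defines an operator $\sM$ by $\int f(\omega)g(\omega')\,d\lambda=\int(\sM f)g\,d\mu$. It is the \emph{graph} of an automorphism $z$ if $\sM=z$. For point realisations and compact models of actions see~\cite[Theorem~2.1.19 and Appendix~B]{Zim}.

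The \emph{spectrum} of $f$ is the support of $\sigma_f$. We use the following standard facts, valid for actions of any real vector space of finite dimension. If $f,g\in L^4$ have compact spectra $S,S'$, then the spectrum of $fg$ lies in $S+S'$. If $f,g\in L^2$ are real and $\sigma_f,\sigma_g$ are mutually singular away from $0$, then
\begin{equation}\label{eq:orth}
\E[fg\mid\cI]=\E[f\mid\cI]\,\E[g\mid\cI].
\end{equation}
If $f$ has compact spectrum $S$, then it has a version for which almost all functions $x\mapsto f(x\omega)$ are smooth, with Fourier transform supported in $S$. On these functions, with $\sD=\nabla/(2\pi i)$, a polynomial $R(\sD)$ acts as the spectral multiplier $R(p)$.

If $\sigma_v$ is carried by $\Upsilon$ and $J$ is an interval, $v_J$ is the spectral projection of $v$ to $\{t\in J\}$. It is real when $v$ is.

\subsection{Fourth moments}

\begin{lemma}\label{lem:wick}
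Almost every ergodic component of a wave is a wave with the same spectral measure. In an ergodic system the waves form a real vector space, and on its closure we have
\begin{equation}\label{eq:wick}
\E v_1v_2v_3v_4=\E v_1v_2\,\E v_3v_4+\E v_1v_3\,\E v_2v_4+\E v_1v_4\,\E v_2v_3.
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be a finite sum of waves in any system. Divide $[0,1]$ into $k$ equal intervals $J$. A symmetric spectral projection of a wave lies in the closed real span of its translates, so it obeys the fourth moment inequality. Hence $\sum_J\E v_J^4\to0$ as $k\to\infty$, and $v_J$ is an $L^4$ limit of projections to closed subintervals of $J$.

Evaluations at four distinct points are linearly independent. So if four points of $\Upsilon$ add up to $0$, then those with any given value of $t$ add up to $0$. Expand $v^4=(\sum_Jv_J)^4$ and apply~\eqref{eq:orth} to products of pairs. A term in which some interval occurs exactly once has conditional expectation $0$, and $\E[v_J^2v_{J'}^2\mid\cI]$ factorises when $J\ne J'$. Also $\E[v^2\mid\cI]=\sum_J\E[v_J^2\mid\cI]$. Letting $k\to\infty$ we obtain
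\begin{equation}\label{eq:cond}
\E[v^4\mid\cI]=3\,\E[v^2\mid\cI]^2.
\end{equation}
If $v$ is a real combination of translates of one wave, then~\eqref{eq:cond} and $\E v^4\le3(\E v^2)^2$ force $\E[v^2\mid\cI]$ to be constant. Using countably many such $v$ we get the first assertion. In an ergodic system~\eqref{eq:cond} reads $\E v^4=3\|v\|^4$, and the rest follows by continuity and polarisation.
\end{proof}

\subsection{Extremal waves}

\emph{From here to the end of Section~\ref{sec:proof} we assume that Theorem~\ref{thm:wave} is false.} Then some wave $u_0$ has $\E\exp(iu_0)\ne\exp(-\|u_0\|^2/2)$. So for some function $F(y)=\cos(y+\zeta)$ and some $0<\kappa<1$ the functional
$$
Q(u)=\E F(u)-\psi(\|u\|^2),\qquad\psi(\tau)=F(0)\exp(-\tau/2)+\kappa\tau,
$$
is positive at $u_0$. Put $\sigma=\sigma_{u_0}$.

Among all waves with $\sigma_u\le\sigma$, in all systems, $Q$ attains its maximum. Indeed, the fields $(T_xu)$ are bounded in $L^4$ and equicontinuous in $L^2$. A maximising sequence therefore has a subsequence whose finite-dimensional distributions and covariances converge, and the limit is a wave with $\sigma_u\le\sigma$. By Lemma~\ref{lem:wick} we can choose a maximiser $u$ in an ergodic system. A \emph{copy} is a function $v$ on an ergodic system such that the fields $(T_xv)$ and $(T_xu)$ have the same law.

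\begin{lemma}\label{lem:finite}
There is $\eps_0>0$, depending only on $\kappa$, with the following property. For every copy $v$ in an ergodic system there is a subspace $\cL\subseteq L^2$ with $\dim\cL\le8\kappa^{-2}$ such that
$$
\|v'-v''\|\le2\kappa^{-1/2}\|\operatorname{pr}_\cL(v'-v'')\|
$$
for all copies $v',v''$ in this system at distance less than $\eps_0$ from $v$.
\end{lemma}

\begin{proof}
Put $w=(v'+v'')/2$, $\Delta=(v'-v'')/2$ and $\tau=\|v\|^2$. By Lemma~\ref{lem:wick}, $w$ is a wave. Moreover $\sigma_w\le\sigma$ and $\|w\|^2=\tau-\|\Delta\|^2$. Hence
\begin{align*}
0&\le Q(v')+Q(v'')-2Q(w)\\
&=2\E[F(w)(\cos\Delta-1)]-2\psi(\tau)+2\psi(\tau-\|\Delta\|^2)\\
&=-\E[F(v)\Delta^2]-2\psi'(\tau)\|\Delta\|^2+O(\eps_0\|\Delta\|^2),
\end{align*}
where we used $\E\Delta^4=3\|\Delta\|^4$ and $|F(w)-F(v)|\le|w-v|$. Since $Q(v)>0$, we have $2\psi'(\tau)\ge2\kappa-\E F(v)$. With $f=\E F(v)-F(v)$ and $\eps_0$ small, we obtain
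\begin{equation}\label{eq:gap}
\E[f\Delta^2]\ge\kappa\|\Delta\|^2.
\end{equation}

Let $(w_i)$ be an orthonormal basis of the closed span of the waves. By~\eqref{eq:wick} the functions $w_iw_j$, $i<j$, and $(w_i^2-1)/\sqrt2$ are orthonormal. As $\E f=0$ and $\|f\|\le1$, Bessel's inequality gives $\sum_{i,j}(\E fw_iw_j)^2\le2$. So the quadratic form in~\eqref{eq:gap} has Hilbert--Schmidt norm at most $\sqrt2$. Let $\cL$ be spanned by its eigenvectors with eigenvalue above $\kappa/2$. Then $\dim\cL\le8\kappa^{-2}$, and~\eqref{eq:gap} yields $\kappa\|\Delta\|^2/2\le\sqrt2\|\operatorname{pr}_\cL\Delta\|^2$.
\end{proof}

\subsection{The group of symmetries}

\begin{lemma}\label{lem:Lie}
There are an ergodic system $(\Omega,\mu)$, a copy $u$ on it, a second countable Lie group $Z$ of automorphisms containing all $T_x$ in its centre, and a finite tuple $\vu$ of elements of $Zu$, such that:
\begin{itemize}
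\item[(i)] $Zu$ generates the $\sigma$-algebra of $\Omega$;
\item[(ii)] $z\mapsto z\vu$ is an injective $C^1$ immersion;
\item[(iii)] for all small $\eps_1>0$ the set $\cZ=\{z\in Z:~\|z\vu-\vu\|\le\eps_1\}$ is compact, and every ergodic self-joining $\lambda$ with $\int|\vu(\omega)-\vu(\omega')|^2d\lambda\le\eps_1^2$ is the graph of an element of $\cZ$.
\end{itemize}
\end{lemma}

\begin{proof}
Given a copy $v$ and $k\ge1$, consider $1/k$-separated sets of copies at distance less than $\eps_0$ from $v$. By Lemma~\ref{lem:finite} their size is bounded uniformly over all ergodic extensions, so we may pass to an extension where it is largest. Do this successively for every $k$ and every $v$ in a countable dense set of copies at each stage, and take the inverse limit $\Omega_1$. Let $\cO_1$ be the closure of the set of copies appearing at finite stages. By maximality, any copy in an ergodic extension of $\Omega_1$ at distance less than $\eps_0$ from $\cO_1$ belongs to $\cO_1$.

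Call the set of copies joined to $u$ by a chain of copies with steps shorter than $\eps_0$ the \emph{cluster} of $u$. Let $\cO\subseteq\cO_1$ be the cluster of $u$ in $\Omega_1$. It is closed and $V$-invariant; let $\Omega_2$ be the factor it generates. Any ergodic extension of $\Omega_2$ has an ergodic joining with $\Omega_1$ over $\Omega_2$, so $\cO$ is the whole cluster of $u$ in every such extension. Thus in an ergodic self-joining of $\Omega_2$ with $\|u(\omega)-u(\omega')\|<\eps_0$ the two images of $\cO$ coincide. Such a joining is the graph of an element of the group $Z_2$ of automorphisms which commute with $V$ and preserve $\cO$.

By Lemma~\ref{lem:finite}, the copies reached from $u$ in a bounded number of steps form a totally bounded set. Since $Z_2$ acts on $\cO$ by isometries, the Arzel\`a--Ascoli theorem shows that $\{z:~\|zu-u\|\le\eps_0/2\}$ is compact in the strong topology. So $Z_2$ is locally compact and the stabiliser of $u$ is compact. In a totally disconnected locally compact group every compact subgroup lies in a compact open one. Hence $Z_2$ has an open subgroup $Z_3$ which contains this stabiliser and is compact modulo its identity component. By compactness, $Z_3$ contains all $z$ with $\|zu-u\|$ small.

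By the Gleason--Yamabe theorem~\cite[Section~4.6]{MoZi}, $Z_3$ has arbitrarily small compact normal subgroups $Z_4$ with $Z_3/Z_4$ a Lie group. For small $Z_4$ we can approximate an orthonormal basis of the space $\cL$ attached to $u$ by $Z_4$-invariant vectors $f_i$ which are smooth for $Z_3/Z_4$. Lemma~\ref{lem:finite} then gives
$$
\|zu-u\|\ll\sum_i|\langle zu-u,f_i\rangle|
$$
for $z$ near $1$. Therefore $Z_4$ fixes $u$, and hence all of $Z_3u$, and the map $z\mapsto zu$ is locally Lipschitz on $Z_3/Z_4$. So $u$ is in the domain of every infinitesimal generator, and this map is $C^1$.

Let $\Omega$ be the factor generated by $Z_3u$, and let $Z$ be the quotient of $Z_3$ acting faithfully on it. Closed subgroups of a compact Lie group satisfy the descending chain condition, so some finite tuple $\vu$ from $Zu$, containing $u$, has trivial stabiliser. This gives (i) and (ii). Ergodic self-joinings of $\Omega$ lift to ergodic self-joinings of $\Omega_2$, which gives (iii).
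\end{proof}

By (ii) and compactness, $\cZ$ shrinks to the identity as $\eps_1\to0$.

\subsection{Enlarging the acting group}

Let $\fz$ be the Lie algebra of $Z$ and $\cH$ the closed complex span of $Zu$. Then $\fz$ acts faithfully on the smooth vectors of $\cH$, and identities between operators are understood on these vectors. The functions $h$ and $t$ define bounded operators on $\cH$ commuting with $Z$, and $t$ has no eigenvectors. A polynomial $g\in V$ acts as $2\pi ihg(t)$, so we regard $V$ as a central subalgebra of $\fz$. Let $P_0,\ldots,P_3\in V$ be the monomials.

A \emph{string of degree $m$} is a sequence $X_0,\ldots,X_m\in\fz$ with $X_0\ne0$ and $X_j=t^jX_0$. Its terms commute and are linearly independent, and $P_0,\ldots,P_3$ is an example. \emph{We fix a string $X_0,\ldots,X_m$ of maximal degree}, so $m\ge3$. Let $\cB$ be the $\sigma$-algebra of sets invariant under the flows of all $X_j$. Let $Z_*$ be the closed subgroup of $Z$ fixing every $\cB$-measurable function, and $\fz_*$ its Lie algebra.

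Consider an abelian subalgebra $A$ with
\begin{equation}\label{eq:A}
V+\R X_0+\ldots+\R X_m\subseteq A\subseteq V+\fz_*.
\end{equation}
Put $A_*=A\cap\fz_*$, so that $A=V+A_*$, and write $T_x=\exp x$ for $x\in A$. Let $Z_A$ be the centraliser of $A$ in $Z_*$, with Lie algebra $\fz_A$. Diagonalising $A$ gives a direct integral $\cH=\int_{A^*}\cH_p\,d\nu(p)$ with a symmetric probability measure $\nu$, and the action of $Z_A$ decomposes into continuous unitary representations $\rho_p$, see~\cite[Section~7.4]{Fol}. Let $\fk_p$ be the Lie algebra of $\ker\rho_p$, an ideal of $\fz_A$. For almost all $p$,
$$
p(P_j)=ht^j,\qquad p(X_j)=st^j,\qquad\text{where }s=p(X_0),
$$
and the distribution of $t=t(p)$ has no atoms. Vectors supported on $\{s=0\}$ are $\cB$-measurable, so
\begin{equation}\label{eq:s0}
\fz_*\text{ annihilates the vectors supported on }\{s=0\}.
\end{equation}

Let $I$ be the ideal of real polynomials on $A^*$ vanishing $\nu$-almost everywhere, and $\widehat\Sigma$ its zero set. For $p\in\widehat\Sigma$ put
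$$
\cN_p=\{\nabla R(p):~R\in I\}\subseteq A,\qquad\cT_p=\cN_p^\perp\subseteq A^*.
$$
With $p_j=p(P_j)$ and $q_j=p(X_j)$, the ideal contains $\prod_{1\le|k|\le H}(p_0-k)$ and, for $j\ge1$, the polynomials $p_0^{j-1}p_j-p_1^j$ and $p_0^jq_j-p_1^jq_0$. Thus, modulo $\cN_p$,
\begin{equation}\label{eq:rel}
P_j\equiv jt^{j-1}P_1,\qquad X_j\equiv t^jX_0+jt^{j-1}(s/h)P_1\qquad(j\ge0).
\end{equation}

A \emph{derivation} is a linear map $\delta:A\to\fz_A$ with $\delta\cN_p\subseteq\fk_p$ for almost all $p$. Equivalently, if $(Y_i)$ is a basis of $A$, used as coordinates on $A^*$, then we have the operator identities
\begin{equation}\label{eq:der}
\sum_i(\partial_iR)(p)\,\delta(Y_i)=0,\qquad R\in I.
\end{equation}
A \emph{biderivation} is a bilinear map $A\times A\to\fz_A$ which is a derivation in each variable.

\begin{definition}
We call $A$ \emph{admissible} if there are a symmetric Borel set $\Sigma\subseteq\widehat\Sigma$ of full measure, a number $b>0$ and a Borel function $C:\Sigma\to[1,\infty)$ such that:
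\begin{itemize}
\item[(A1)] if $p_1,\ldots,p_4\in\Sigma$, $p_1-p_2=p_3-p_4$, and $\{t(p_1),t(p_2)\}$ is disjoint from $\{t(p_3),t(p_4)\}$, then $p_1=p_2$;
\item[(A2)] for $p,p'\in\Sigma$, $\xi\in\cT_p$ and $\xi'\in\cT_{p'}$,
$$
|t(p)-t(p')|^b\,(|\xi|+|\xi'|)\le C(p)C(p')|\xi-\xi'|;
$$
\item[(A3)] every biderivation vanishes.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:base}
The algebra $A=V+\R X_0+\ldots+\R X_m$ is admissible.
\end{lemma}

\begin{proof}
Since $m\ge3$, (A1) follows from the linear independence of four evaluations. If $\xi\in\cT_p$, then by~\eqref{eq:rel} both sequences $(\xi(P_j))$ and $(\xi(X_j))$ are combinations of $(t^j)$ and $(jt^{j-1})$. The confluent Vandermonde determinant at $t,t'$, with $0\le j\le3$, equals $(t-t')^4$. This gives (A2) with $b=4$.

Let $B$ be a biderivation, and consider the operators $b_0=B(P_1,X_0)$ and $b_1=(s/h)B(P_1,P_1)$. By~\eqref{eq:rel},
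\begin{equation}\label{eq:bij}
\frac{B(P_{i+1},X_j)}{i+1}=t^{i+j}b_0+jt^{i+j-1}b_1\in\fz,\qquad0\le i\le2,\quad0\le j\le m.
\end{equation}
Subtracting the case $(i+1,j)$ from the case $(i,j+1)$, we find that $t^kb_1\in\fz$ for $0\le k\le m$. Then~\eqref{eq:bij} gives $t^kb_0\in\fz$ for $0\le k\le m+1$, so $b_0=0$ by the maximality of $m$. Now the case $(2,m)$ gives $t^{m+1}b_1\in\fz$, so $b_1=0$. By~\eqref{eq:s0}, $B(P_1,P_1)=0$. Exchanging the variables gives $B(X_0,P_1)=0$. Finally $B(X_i,X_j)=t^{i+j}B(X_0,X_0)$, and there is no string of degree $2m$. Hence $B(X_0,X_0)=0$, and $B=0$ by~\eqref{eq:rel}.
\end{proof}

\emph{From now on $A$ is an admissible algebra of maximal dimension, and $D=\dim A$.} Let $G$ be the closed group of all $\Lambda\in\mathrm{GL}(A)$ such that $(\Lambda-1)A\subseteq A_*$ and $R\circ\Lambda^T\in I$ for all $R\in I$. Let $\fg$ be its Lie algebra.

\begin{lemma}\label{lem:der}
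Every derivation maps $A$ into $A_*$ and belongs to $\fg$.
\end{lemma}

\begin{proof}
Let $\delta$ be a derivation. Since the $\fk_p$ are ideals, $(x,y)\mapsto[\delta x,\delta y]$ is a biderivation, and so vanishes. Thus $\widetilde A=A+\delta A$ is abelian and satisfies~\eqref{eq:A}. We show that it is admissible.

Write a point $\tilde p\in\widetilde A^*$ as $(p,q)\in A^*\times A^*$, where $p=\tilde p|_A$ and $q=\tilde p\circ\delta$. By~\eqref{eq:der}, for each $R\in I$ the ideal of $\widetilde A$ contains
\begin{equation}\label{eq:R'}
R(p)\qquad\text{and}\qquad q(\nabla R(p)).
\end{equation}
Hence the set $\widetilde\Sigma$ of points of its zero set with $p\in\Sigma$ has full measure, and $q\in\cT_p$ on it. In the situation of (A1) we first get $p_1=p_2$ and $p_3=p_4$, and then $q_1-q_2=q_3-q_4\in\cT_{p_1}\cap\cT_{p_3}=\{0\}$.

Differentiate~\eqref{eq:R'} for a finite set of generators of $I$. We see that a tangent vector $(\xi,\eta)$ at $(p,q)$ has $\xi\in\cT_p$, and that the distance from $\eta$ to $\cT_p$ is at most $|\xi|$ times a finite Borel function of $(p,q)$. Applying (A2) first to the components $\xi$ and then to the projections of the components $\eta$, we obtain (A2) for $\widetilde A$ with exponent $2b$.

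By~\eqref{eq:der} and~\eqref{eq:R'}, a derivation of $\widetilde A$ restricts to a derivation of $A$, and if this restriction vanishes, then its composition with $\delta$ is a derivation of $A$. So for a biderivation $B$ of $\widetilde A$ we find successively that $B(x,y)$, $B(\delta x,y)$, $B(x,\delta y)$ and $B(\delta x,\delta y)$ are biderivations of $A$, and vanish. This is (A3).

By maximality $\delta A\subseteq A\cap\fz_*$. Now~\eqref{eq:R'} says that the linear vector field $p\mapsto\delta^Tp$ preserves $I$. It does not raise degrees, so its flow preserves $I$ too.
\end{proof}

\subsection{Drift of nearby orbits}

We choose a compact metric model of $\Omega$ on which $A$ acts continuously. We also choose a factor map $\pi$ for $\cB$, equivariant on an invariant set of full measure, with $A_*$ acting trivially on its range. Write
$$
f^{\omega,\Lambda}(x)=f((\Lambda x)\omega),\qquad f^\omega=f^{\omega,1}\qquad(x\in A).
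$$

Let $\cD$ be a countable dense set of real functions in $\cH$, each with compact $A$-spectrum contained in $\Sigma$. We include in $\cD$ the components of the spectral projections of $\vu$ to an increasing sequence of symmetric compact subsets of $\Sigma$, exhausting $\nu$, on each of which $C(p)$ is bounded. Let $\cF$ consist of the functions $v_J$, for $v\in\cD$ and $J$ with rational endpoints, all their derivatives along $A$, and a countable dense set of bounded functions of $\pi(\omega)$. For $f\in\cF$ fix continuous functions $f_k\to f$ in $L^4$.

By the pointwise ergodic theorem and Egorov's theorem there is a Borel set $\Omega_0$ with $\mu(\Omega_0)>3/4$ and the following property. If $g$ is continuous, or is one of $|f|^4$, $|f-f_k|^4$, then the mean of $g^\omega$ over the dilate by $K$ of any fixed rational box tends to $\E g$ as $K\to\infty$, uniformly for $\omega\in\Omega_0$. We also remove from $\Omega_0$ the null sets where the stated properties of $\pi$ or of the sample functions fail.

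Suppose that $\omega_n,\omega_n'\in\Omega_0$, $\pi(\omega_n)=\pi(\omega'_n)$, $K_n\to\infty$, and $\Lambda_n,\Lambda_n'\to1$ in $G$. Along a subsequence, the images of Lebesgue measure under
$$
y\mapsto\left(y,\ (K_n\Lambda_ny)\omega_n,\ (K_n\Lambda_n'y)\omega_n'\right)
$$
converge vaguely to a measure $dy\,d\lambda_y$ on $A\times\Omega^2$. We call $(\lambda_y)$ a \emph{limit family}. For almost all $y$, the measure $\lambda_y$ has marginals $\mu$. It is $A$-invariant, because a fixed translation of both points corresponds to a shift of $y$ by $O(1/K_n)$. By the choice of $\Omega_0$, the convergence holds also for products of a Schwartz function of $y$ with up to four functions from $\cF$, each evaluated at $\omega$ or $\omega'$. Since $(\Lambda_n-\Lambda_n')A\subseteq A_*$, the operator $\sM_y$ of $\lambda_y$ fixes all $\cB$-measurable functions. Put
$$
E(y)=\int|\vu(\omega)-\vu(\omega')|^2\,d\lambda_y.
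$$

\begin{lemma}\label{lem:drift}
There are $\eps_2,C_0>0$ such that every limit family with $\fint_{B_1}E\le\eps_2^2$ satisfies
$$
\sM_y=z_0T_{\delta y}\qquad\text{for almost all }y\in A,
$$
for some $z_0\in\cZ$ and $\delta\in\fg$ with $|\delta|\le C_0$.
\end{lemma}

\begin{proof}
Let $\sC_y$ be the compression of $\sM_y$ to $\cH$. It commutes with $A$, so it decomposes into contractions $\sC_y(p)$, which we take to be jointly measurable.

\smallskip
\emph{Step 1. For almost all $p$, the function $y\mapsto\sC_y(p)$ is invariant under translations by $\cN_p$, up to null sets.}

Let $v,w\in\cD$, $R\in I$ and $\phi\in C_c^\infty(A)$. Put $v_n=v^{\omega_n,\Lambda_n}$ and $w_n=w^{\omega_n',\Lambda_n'}$. As $G$ preserves $I$, we have $R(\sD)v_n=R(\sD)w_n=0$. Hence
$$
K_n^{1-D}\int_AR(\sD)\left[\phi(x/K_n)v_n(x)\right]w_n(x)\,dx=0.
$$
Expand by the Leibniz rule. The terms with no derivative on $\phi$ add up to zero, and those with at least two are $O(1/K_n)$. In the limit,
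$$
\sum_i\int_A\partial_i\phi(y)\,\langle\sC_y(\partial_iR)(p)v,w\rangle\,dy=0.
$$
Since $\cD$ is dense, for almost all $p$ the distributional derivative of $\sC_y(p)$ in the direction $\nabla R(p)$ vanishes. Now let $R$ run over generators of $I$.

\smallskip
\emph{Step 2. For almost all $y$, almost every ergodic component of $\lambda_y$ has the same compression $\sC_y$.}

Let $S,S'\subseteq\Sigma$ be compact sets with disjoint ranges of $t$. For $p_1,p_2\in\widehat\Sigma$ close enough to $S$ and $p_3,p_4\in\widehat\Sigma$ close enough to $S'$ we have
\begin{equation}\label{eq:bilip}
|p_1-p_2|\ll_{S,S'}|p_1-p_2-p_3+p_4|.
\end{equation}
Otherwise take a convergent sequence of counterexamples. By (A1) the limits satisfy $p_1=p_2$ and $p_3=p_4$. The normalised differences then accumulate at a unit vector in $\cT_{p_1}\cap\cT_{p_3}$, contrary to (A2).

Fix $v,w\in\cD$ and divide $[0,1]$ into $k$ equal intervals $J$. On $(\Omega^2,\lambda_y)$ put $f_J=v_J(\omega)w_J(\omega')$ and $c_J=\E[f_J\mid\cI]$. By~\eqref{eq:orth} and the ergodicity of the marginals,
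$$
c:=\E[v(\omega)w(\omega')\mid\cI]=\sum_Jc_J,\qquad|c_J|\le\|v_J\|\|w_J\|.
$$
Let $\chi\not\equiv0$ be a real Schwartz function on $A$ with compactly supported Fourier transform, and set
$$
g_{J,n}(y)=\chi(y)\,v_J^{\omega_n,\Lambda_n}(K_ny)\,w_J^{\omega_n',\Lambda_n'}(K_ny).
$$
If $S$ is the union of the $A$-spectra of $v_J$ and $w_J$, then $\widehat g_{J,n}$ is supported within $O(1)$ of $K_n(\Lambda_n^TS-\Lambda_n'^TS)$. Suppose $J,J'$ have disjoint closures. By~\eqref{eq:bilip} the supports of $\widehat g_{J,n}$ and $\widehat g_{J',n}$ meet only inside a ball independent of $n$. Also $\widehat g_{J,n}$ converges pointwise and boundedly to the Fourier transform of $\chi(y)\int f_J\,d\lambda_y$. Passing to the limit in Plancherel's formula for $\int g_{J,n}g_{J',n}$, we obtain
$$
\int_A\chi(y)^2\operatorname{Cov}_{\lambda_y}(f_J,f_{J'})\,dy=0.
$$
The $V$-spectra of $f_J$ and $f_{J'}$ meet only at $0$, so by~\eqref{eq:orth} we may replace them here by $c_J$ and $c_{J'}$. Summing over all pairs of intervals gives
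$$
\int_A\chi(y)^2\operatorname{Var}_{\lambda_y}(c)\,dy\ll\sum_J\|v_J\|^2\|w_J\|^2,
$$
which tends to $0$ as $k\to\infty$. Since $\chi\ne0$ almost everywhere, Step~2 follows.

\smallskip
\emph{Step 3. A mean value inequality.}

By Step~2 and Lemma~\ref{lem:Lie}, if $E(y)\le\eps_1^2$ then almost all components of $\lambda_y$ are graphs of one element $z(y)\in\cZ$. Thus $\sM_y=z(y)$, and $z(y)\in Z_A$. We take $\eps_1$ so small that every $z\in\cZ\cap Z_A$ equals $\exp Y$ with $Y\in\fz_A$, $|Y|\ll\|z\vu-\vu\|$ and $|\operatorname{ad}Y|<1$. For such $z$,
\begin{equation}\label{eq:fibre}
\|(\rho_p(z)-1)\vu(p)\|^2\le\|(Y\vu)(p)\|^2\le W(p)\|z\vu-\vu\|^2
\end{equation}
with a fixed $W\in L^1(\nu)$, as one sees by expanding $Y$ in a basis. We may assume $W(p)\ge4\eps_1^{-2}\|\vu(p)\|^2$. Then the function
$$
E(y,p)=2\|\vu(p)\|^2-2\operatorname{Re}\langle\sC_y(p)\vu(p),\vu(p)\rangle
$$
is invariant along $\cN_p$ and satisfies, almost everywhere,
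\begin{equation}\label{eq:E}
E(y)=\int E(y,p)\,d\nu(p),\qquad0\le E(y,p)\le W(p)E(y).
\end{equation}
We claim that these properties alone, on $B(y,2r)$, imply
\begin{equation}\label{eq:mv}
E(y)\ll\fint_{B(y,2r)}E\qquad\text{for almost all }y.
\end{equation}

By~\eqref{eq:E} there is $\beta>0$ such that
\begin{equation}\label{eq:most}
E(y)\le2\int_{p\notin S}E(y,p)\,d\nu(p)\qquad\text{whenever }\nu(S)\le\beta.
\end{equation}
Choose $S_0$ with $\nu(S_0)\le\beta/2$ outside which $C(p)$ is bounded. Choose $\tau>0$ such that all the sets $S(p)=S_0\cup\{p':~|t(p')-t(p)|<\tau\}$ have measure at most $\beta$. Let $p\notin S_0$ and $p'\notin S(p)$. By (A2) the addition map $\cN_p\times\cN_{p'}\to A$ has a right inverse of norm $O(1)$. So if $\eta,\eta'$ are uniform in $\cN_p\cap B_r$ and $\cN_{p'}\cap B_r$, then $\eta+\eta'$ has density $O(r^{-D})$. Using invariance twice, together with~\eqref{eq:E} and~\eqref{eq:most}, we get
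\begin{align*}
E(y,p)&=\fint E(y+\eta,p)\,d\eta\\
&\le2W(p)\int_{p'\notin S(p)}\fint\fint E(y+\eta+\eta',p')\,d\eta\,d\eta'\,d\nu(p')\\
&\ll W(p)\fint_{B(y,2r)}E.
\end{align*}
Integrating over $p\notin S_0$ proves~\eqref{eq:mv}.

\smallskip
\emph{Step 4. The drift is linear near the origin.}

By~\eqref{eq:mv}, $E\ll\eps_2^2$ almost everywhere on $B_{1/2}$. For small $\eps_2$ we therefore have $\sM_y=z(y)$ there, and all $z(y)^{-1}z(y')$ lie in $\cZ\cap Z_A$. For $|x|<1/4$ the function $\|(\sC_{y+x}(p)-\sC_y(p))\vu(p)\|^2$ is invariant along $\cN_p$, and by~\eqref{eq:fibre} it obeys the bound in~\eqref{eq:E} on $B_{1/4}$. So~\eqref{eq:mv} gives
$$
\operatorname*{ess\,sup}_{y\in B_{1/8}}\|z(y+x)\vu-z(y)\vu\|^2\ll\int_{B_{1/4}}\|z(y+x)\vu-z(y)\vu\|^2\,dy.
$$
The right side tends to $0$ with $x$. Hence we may assume that $z(y)$ is continuous on $B_{1/8}$.

Write $z(y)=z_0\exp\Phi(y)$ with $z_0=z(0)$ and $\Phi(y)\in\fz_A$ small. By Step~1, for almost all $p$ the image of $\exp\Phi(y)$ in $Z_A/\ker\rho_p$ is constant on segments parallel to $\cN_p$. Since $|\operatorname{ad}\Phi(y)|<1$, the exponential map of this quotient is locally injective at the image of $\Phi(y)$. By continuity, $\Phi$ is constant modulo $\fk_p$ on these segments. It follows that the second derivative of any mollification of $\Phi$, at any point, is a biderivation. By (A3), $\Phi$ is the restriction of a linear map $\delta$. This map is a derivation of norm $O(1)$, and $\delta\in\fg$ by Lemma~\ref{lem:der}.

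\smallskip
\emph{Step 5. Continuation.}

Replace $\sM_y$ by $z_0^{-1}\sM_yT_{-\delta y}$. Since $p(\delta\eta)=0$ for $\eta\in\cN_p$, the conclusions of Steps 1--3 remain valid, and now $E=0$ almost everywhere on $B_{1/8}$. Suppose that there is a largest ball $B_r$ with this property, and let $|y_0|=r$. For almost all $p$, the function $E(\cdot,p)$ vanishes almost everywhere on the open set $B_r+\cN_p$. This set contains $y_0$ unless $y_0$ is orthogonal to $\cN_p$, which by (A2) happens for at most one value of $t(p)$. So some neighbourhood of $y_0$ lies in $B_r+\cN_p$ for all $p$ outside a set of measure at most $\beta$. By~\eqref{eq:most}, $E=0$ almost everywhere near $y_0$. As the sphere is compact, this contradicts the choice of $r$. Thus $E=0$ almost everywhere, and the new operators $\sM_y$ equal the identity.
\end{proof}

\subsection{Counting orbit segments}

Fix a spectral projection $U$ of $\vu$, among those placed in $\cD$, such that $\|U-\vu\|\le\eps_2/4$ and its $A$-spectral measure $\sigma_U$ (summed over the components) is not carried by a proper subspace. This is possible because no nonzero element of $A$ annihilates $\vu$. Note that $\sigma_U\{t\in J\}\ll|J|^c$ for some $c>0$.

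We use the following consequence of the fundamental theorem of calculus. If affine maps $\gamma,\gamma'$ send $B_R$ into $B_{2R}$ and have linear parts within $1/2$ of the identity, then
\begin{equation}\label{eq:lip}
\|f\circ\gamma-f\circ\gamma'\|_R\ll\sup_{B_R}|\gamma-\gamma'|\cdot\|\nabla f\|_{2R}.
\end{equation}
For $\omega\in\Omega_0$ and $R\ge1$ we have $\|U^\omega\|_R+\|\nabla U^\omega\|_R\ll1$.

\begin{lemma}\label{lem:cover}
Let $0<\eps\le\eps_2/2$ and $\vartheta>0$, and let $K$ be large in terms of them. For each value $\theta$ of $\pi$, the set $\Omega_0\cap\pi^{-1}(\theta)$ has a Borel partition into at most $K^\vartheta$ classes, and a Borel map $\omega\mapsto\Lambda_\omega\in G$ with $|\Lambda_\omega-1|\le1/10$, such that
$$
\|U^{\omega,\Lambda_\omega}-U^{\omega',\Lambda_{\omega'}}\|_R\le2\eps,\qquad K^\vartheta\le R\le K,
$$
whenever $\omega,\omega'$ lie in the same class.
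\end{lemma}

\begin{proof}
Let $\cG$ be a finite set of continuous functions such that each $zU$, $z\in\cZ$, is within $\eps/4$ of one of them in $L^2$. Fix a large $L$. We claim that for large $K_0$ the following holds. Suppose $K'\ge K_0$, the points $\omega,\omega'\in\Omega_0$ lie in one fibre of $\pi$, the maps $\Lambda,\Lambda'\in G$ are within $K_0^{-1/2}$ of $1$, and $\|U^{\omega,\Lambda}-U^{\omega',\Lambda'}\|_{K'}\le\eps$. Then there are $g\in\cG$ and $\delta\in\fg$ with $|\delta|\le C_0$ and
\begin{equation}\label{eq:step}
\max_{K'/L\le R\le LK'}\|U^{\omega,\Lambda\exp(-\delta/K')}-g^{\omega',\Lambda'}\|_R<\eps/2.
\end{equation}

Indeed, a sequence of counterexamples with $K_0\to\infty$ yields a limit family to which Lemma~\ref{lem:drift} applies. So $(T_{-\delta y}U)(\omega)=(z_0U)(\omega')$ holds $\lambda_y$-almost surely. Choose $g$ within $\eps/4$ of $z_0U$. We have $K'\Lambda\exp(-\delta/K')y=K'\Lambda y-\delta y+o(1)$ for bounded $y$. Approximating $U$ by continuous functions, we see that the left side of~\eqref{eq:step} tends to $\|z_0U-g\|\le\eps/4$. This proves the claim.

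Put $K_i=L^iK_0$. We construct successively finer partitions and maps $\Lambda^{(i)}_\omega$ such that at stage $i$ the functions $U^{\omega,\Lambda^{(i)}_\omega}$ of one class are $\eps$-close in $\|\cdot\|_{K_i}$. At stage $0$ take $\Lambda^{(0)}_\omega=1$. By Rellich's compactness theorem, a number of classes depending only on $\eps$ and $K_0$ suffices. To pass to stage $i+1$, fix a point $\omega'$ in each class and apply the claim with $K'=K_i$. Split the class according to $g$, and put $\Lambda^{(i+1)}_\omega=\Lambda^{(i)}_\omega\exp(-\delta/K_i)$. Since $\delta$ can be taken from a countable dense set, all choices are Borel. At all stages $|\Lambda^{(i)}_\omega-1|\ll1/K_0$, so the construction can continue.

Stop one stage after $K_i$ first exceeds $K$. The number of classes is $O_{\eps,K_0}((\#\cG)^{\log K/\log L})$, which is at most $K^\vartheta$ for suitable $L$. If $K_{i-1}\le R\le K_i$, then by~\eqref{eq:step} the functions of one class are $\eps$-close in $\|\cdot\|_R$ at stage $i+1$. Later stages change $\Lambda^{(i+1)}_\omega$ by $O(1/K_{i+1})$ in total. By~\eqref{eq:lip} this costs $O(1/L)$, which is at most $\eps$ for large $L$.
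\end{proof}

\section{Proof of Theorem~\ref{thm:wave}}\label{sec:proof}

\subsection{Almost periods are rare}

Put $\Pi(\eps)=\{x\in A:~\|T_xU-U\|\le\eps\}$.

\begin{lemma}\label{lem:rare}
There are $\eps_3,c_0>0$ with the following property. Let $\alpha$ be the identity, or $\alpha=(\Lambda-1)/|\Lambda-1|$ with $\Lambda\in G\setminus\{1\}$ close to $1$. Uniformly in $\alpha$, $x_0\in A$ and $R\ge1$, the proportion of $y\in A_*\cap B_R$ with $x_0+\alpha y\in\Pi(2\eps_3)$ is $O(R^{-c_0})$. The same holds for the proportion of $y\in B_R$.
\end{lemma}

\begin{proof}
The last assertion follows from the first by Fubini's theorem. In the second case, $\Lambda-1$ is $\log\Lambda$ composed with a map close to $1$ which preserves $A_*$. So we may assume instead that $\alpha\in\fg$ and $|\alpha|=1$.

We find a set $S$ in the spectrum of $U$ with $\sigma_U(S)\gg1$ and
\begin{equation}\label{eq:sep}
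\left|(\alpha^Tp-\alpha^Tp')|_{A_*}\right|\gg|t(p)-t(p')|^{b+4},\qquad p,p'\in S.
\end{equation}
For the identity take $S=\{|s|\ge c_1\}$ with a small constant $c_1$, and use $t=p(X_1)/p(X_0)$. Now let $\alpha\in\fg$ and $\xi=\alpha^Tp$. Then $\xi\in\cT_p$, and by~\eqref{eq:s0} we have $\xi=0$ almost everywhere on $\{s=0\}$. Moreover $\xi$ is bounded and $\int|\xi|^2d\sigma_U\gg1$. So $S=\{|\xi|\ge c_1,\ |s|\ge c_1\}$ has measure $\gg1$ for small $c_1$, uniformly in $\alpha$. Take $p,p'\in S$, with corresponding $\xi,\xi'$ and $t\ne t'$. By~\eqref{eq:rel} for $X_0,\ldots,X_3$ and the confluent Vandermonde determinant,
$$
|\xi(P_1)|+|\xi'(P_1)|\ll|t-t'|^{-4}\left|(\xi-\xi')|_{A_*}\right|.
$$
By~\eqref{eq:rel} the same bound holds for the restrictions of $\xi,\xi'$ to $V$, and hence for $|\xi-\xi'|$. Now (A2) gives~\eqref{eq:sep}.

If $\eps_3$ is small, then $|\int_S\e(p(x))\,d\sigma_U|\gg1$ for all $x\in\Pi(2\eps_3)$. Majorise the ball by a function whose Fourier transform has compact support. Then the mean square of this integral over $x=x_0+\alpha y$, $y\in A_*\cap B_R$, is at most a constant times the $\sigma_U\times\sigma_U$ measure of the pairs for which the left side of~\eqref{eq:sep} is at most $1/R$. This measure is $O(R^{-c/(b+4)})$.
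\end{proof}

\subsection{Choice of an orbit}

We take $c_0=c/(b+4)$ as in the last proof, and fix
$$
r=10D^2+2,\qquad\text{an integer }C_1>4+(10D^2+10)/c_0,\qquad\ell=4^{C_1^r}.
$$
Next fix $\eps>0$ sufficiently small in terms of $D$, $\ell$, $\eps_2$ and $\eps_3$. Finally let $M\to\infty$, and put
$$
M_j=M^{C_1^j},\qquad L_j=M_{j+1}^{1/2},\qquad K=M_r^{10}.
$$
Call $\omega$ \emph{regular} if for $1\le j<r$ we have $\|\nabla U^\omega\|_{2L_j}\le\|\nabla U\|+1$ and
$$
\|T_xU-U\|\le\|U^\omega(\cdot+x)-U^\omega\|_{L_j}+\eps_3/2\qquad\text{for all }|x|\le M_j^2.
$$
If $v$ is a component of $T_xU-U$, then $\operatorname{Cov}(T_yv^2,v^2)=2\langle T_yv,v\rangle^2$ by~\eqref{eq:wick}. So the variance of $\|v^\omega\|_L^2$ is
$$
\ll(\sigma_U\times\sigma_U)\{|p-p'|\le1/L\}\ll L^{-c_0}.
$$
By~\eqref{eq:lip} it is enough to control $O(M_j^{2D})$ values of $x$. Chebyshev's inequality and the ergodic theorem now show that $\omega$ is regular with probability $1-o(1)$. By the maximal ergodic theorem, with probability $1-o(1)$:
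\begin{equation}\label{eq:reg}
\begin{gathered}
\omega\text{ is regular, and for every }R>0\text{ the point }y\omega\\
\text{is regular for at least three quarters of the }y\in B_R.
\end{gathered}
\end{equation}

Disintegrate $\mu$ over $\pi$. Almost all fibre measures are $A_*$-invariant. Choose such a measure $\mu_\theta$ which gives mass more than $1/2$ to the points of $\Omega_0$ satisfying~\eqref{eq:reg}. Apply Lemma~\ref{lem:cover} to this fibre with $K^\vartheta=M$. Refine the partition so that $\Lambda_\omega$ varies by at most $1/M$ on each class. There are now $O(M^{D^2+1})$ classes.

For a Borel set $S$, call $\omega\in S$ \emph{isolated} if $x\omega\in S$ for a proportion less than $\eta$ of the $x\in A_*\cap B_R$. If $x\omega$ is isolated for some $x\in A_*\cap B_{R/2}$, then the visits to $S$ occupy a proportion $O(\eta)$ of $A_*\cap B_{R/2}$. Averaging over $\omega$, we see that the isolated points have $\mu_\theta$-measure $O(\eta)$. We apply this to every class and every $R=M_j$, with $\eta=M^{-D^2-2}$. We obtain a point $\omega\in\Omega_0$ satisfying~\eqref{eq:reg} such that, for $1\le j\le r$,
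\begin{equation}\label{eq:dense}
\begin{gathered}
x\omega\text{ lies in the class of }\omega\text{ for a proportion}\\
\text{at least }M^{-D^2-2}\text{ of the }x\in A_*\cap B_{M_j}.
\end{gathered}
\end{equation}

\subsection{Approximate symmetries}

Fix this $\omega$ and put $f=U^\omega$. Write an affine map $\gamma$ of $A$ as $\gamma(y)=x_\gamma+\Lambda_\gamma y$, and let $a(\gamma)=|\Lambda_\gamma-1|$. Let $\cS_j$ be the set of maps
$$
\gamma(y)=x+\Lambda_{x\omega}\Lambda_\omega^{-1}y
$$
with $x$ as in~\eqref{eq:dense}. These sets increase with $j$. Their elements satisfy $\Lambda_\gamma\in G$ and $a(\gamma)\le2/M$, and Lemma~\ref{lem:cover} gives $\|f\circ\gamma-f\|_R\ll\eps$ for $M\le R\le K/2$.

A \emph{$j$-word} is a product of at most $\ell$ elements of $\cS_j$ or their inverses. For a $j$-word $Y$ we have $|x_Y|\le2\ell M_j$ and $a(Y)\ll\ell/M$. The triangle inequality and changes of variables give
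\begin{equation}\label{eq:word}
\|f\circ Y-f\|_R\ll\ell\eps,\qquad M_j^2\le R\le K/10,
\end{equation}
with an implied constant depending only on $D$.

\begin{lemma}\label{lem:words}
Let $1\le j<r$ and let $Y$ be a $j$-word with $a(Y)\le1/M_{j+1}$. Then $x_Y\in\Pi(\eps_3)$ and $a(Y)\le K^{-1/2}$.
\end{lemma}

\begin{proof}
On $B(y,L_j)$ the map $Y$ differs from the translation by $Y(y)-y$ by at most $L_j/M_{j+1}=o(1)$. Suppose that $y\omega$ is regular, $|Y(y)-y|\le M_j^2$, and the mean of $|f\circ Y-f|^2$ over $B(y,L_j)$ is $O(\ell^2\eps^2)$. Then~\eqref{eq:lip} and the choice of $\eps$ imply that $Y(y)-y\in\Pi(\eps_3)$. By~\eqref{eq:word} this applies to $y=0$, which is the first assertion.

Suppose $a(Y)>K^{-1/2}$, and put $R=M_j/a(Y)$, so that $L_j\le R\le K/20$. By~\eqref{eq:reg}, \eqref{eq:word} and Markov's inequality, the three conditions hold for at least half of the $y\in B_R$. For these $y$ we have $x_Y+(\Lambda_Y-1)y\in\Pi(\eps_3)$. But Lemma~\ref{lem:rare} bounds their proportion by $O(M_j^{-c_0})$, a contradiction.
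\end{proof}

\subsection{Concluding the proof}

Let $\cC_j\subseteq\operatorname{End}A$ be the convex hull of the ball of radius $K^{-1/2}$ and the points $\pm(\Lambda_\gamma-1)$, $\gamma\in\cS_j$. These bodies increase with $j$, and $K^{-D^2/2}\ll\operatorname{vol}\cC_j\ll1$. So for some $j\ge1$ with $j+2<r$ we have $\operatorname{vol}\cC_{j+2}\le K^{1/8}\operatorname{vol}\cC_j$. Adjoining to a symmetric convex body $\cC$ a point outside $\tau\cC$ multiplies the volume of its convex hull by $\gg\tau$. Hence
\begin{equation}\label{eq:convex}
\cC_{j+2}\subseteq O(K^{1/8})\,\cC_j.
\end{equation}

Some $Y_0\in\cS_j$ has $a(Y_0)>1/M_{j+1}$. Otherwise Lemma~\ref{lem:words} would put all $x_\gamma$, $\gamma\in\cS_j$, in $\Pi(\eps_3)$, and~\eqref{eq:dense} would contradict Lemma~\ref{lem:rare} for $\alpha=1$.

Write $[Y,\gamma]=Y\gamma Y^{-1}\gamma^{-1}$. As long as possible, choose $\gamma_i\in\cS_j$ such that $Y_{i+1}=[Y_i,\gamma_i]$ has $a(Y_{i+1})>1/M_{j+1}$. Since $a([Y,\gamma])\le5a(Y)a(\gamma)$, we have $a(Y_i)\le(10/M)^{i+1}$, so the process stops at some $i<C_1^r$. Let $Y$ be the last element. Then $a(Y)>1/M_{j+1}$, while for every $\gamma\in\cS_j$ the $j$-word $[Y,\gamma]$ satisfies $a([Y,\gamma])\le K^{-1/2}$ by Lemma~\ref{lem:words}.

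Thus the linear map $\Lambda\mapsto\Lambda_Y\Lambda-\Lambda\Lambda_Y$ is $O(K^{-1/2})$ on $\cC_j$. By~\eqref{eq:convex},
$$
a([Y,\gamma])\ll K^{-3/8}\qquad\text{for all }\gamma\in\cS_{j+2}.
$$
This is less than $1/M_r$, so Lemma~\ref{lem:words} gives $x_{[Y,\gamma]}\in\Pi(\eps_3)$. The commutator maps $\gamma(Y(0))$ to $Y(\gamma(0))$, whence
$$
x_{[Y,\gamma]}=Y(\gamma(0))-\gamma(Y(0))+O(K^{-3/8}M_{j+2})=(\Lambda_Y-1)x_\gamma+O(M_j).
$$
Therefore the points $(\Lambda_Y-1)x_\gamma$, $\gamma\in\cS_{j+2}$, lie in $O(M_j^D)$ translates of $\Pi(2\eps_3)$. By~\eqref{eq:dense} and Lemma~\ref{lem:rare},
$$
M^{-D^2-2}\ll M_j^D\left(a(Y)M_{j+2}\right)^{-c_0}\le M_j^{D-c_0C_1(C_1-1)}.
$$
By the choice of $C_1$ this fails for large $M$. The contradiction proves Theorem~\ref{thm:wave}.\qed

\section{Proofs of Theorems~\ref{thm:clt} and~\ref{thm:disc}}

Let $d\ge3$, let $(x_0,\vx)$ be uniform in $(\R/\Z)^{d+1}$, and put $f(n)=x_0+x_1n+\ldots+x_dn^d$. As Vandermonde matrices are nonsingular, any four of the values $f(n)$ are independent and uniform modulo $1$.

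\begin{lemma}\label{lem:transfer}
Let $\varphi_{n,N}$, $1\le n\le N$, be real trigonometric polynomials of degree at most $H$ with mean zero. Suppose that $\sum_n\|\varphi_{n,N}\|_{L^2}^2\to\tau$ and that, for some $c,C>0$ and all intervals $J$,
$$
\limsup_{N\to\infty}\sum_{n/N\in J}\|\varphi_{n,N}\|_{L^2}^2\le C|J|^c.
$$
Then $\sum_n\varphi_{n,N}(f(n))$ converges in distribution, jointly with $(x_0,\vx)$, to a centred normal variable of variance $\tau$ independent of $(x_0,\vx)$.
\end{lemma}

\begin{proof}
Consider the random field
$$
u_N(g)=\sum_{n=1}^N\varphi_{n,N}\left(f(n)+g(n/N)\right),\qquad g\in V.
$$
It is stationary, because adding $g(n/N)$ translates $x_0,\ldots,x_3$. Its spectral measure has mass $|\widehat\varphi_{n,N}(h)|^2$ at $h\ev_{n/N}$. A fixed real combination $v$ of its values is a sum of $4$-wise independent centred terms. Since $\max_n\|\varphi_{n,N}\|_{L^2}\to0$, we have
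$$
\E v^4=3(\E v^2)^2+O\Bigl(\sum_n\|\varphi_{n,N}\|_{L^2}^4\Bigr)=3(\E v^2)^2+o(1).
$$
The fields are equicontinuous in $L^2$. So from any sequence of $N$ we can extract one along which the finite-dimensional distributions of $(u_N,x_0,\vx)$ converge. The limit field is given by a wave of variance $\tau$, and is Gaussian by Theorem~\ref{thm:wave}.

Translation of $g$ by $yP_1$ moves $x_1$ by $y/N$. Hence the joint limit is invariant under the flow which translates the field along $P_1$ and fixes $(x_0,\vx)$. On the Gaussian space this flow has continuous spectrum, because $p(P_1)=ht$. It therefore acts ergodically on the field~\cite[Chapter~14]{CFS}, and by the ergodic theorem the field is independent of $(x_0,\vx)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Apply Lemma~\ref{lem:transfer} with $\varphi_{n,N}(y)=\operatorname{Re}(\zeta a_n\e(y))/\|\va\|$ for each $\zeta\in\C$, so that $\tau=|\zeta|^2/2$. We find that $\e(x_0)S_{\va,d}(\vx;N)/\|\va\|$ converges to a standard complex Gaussian independent of $(x_0,\vx)$. By rotation invariance the same holds after multiplication by $\e(-x_0)$. This proves the theorem when $\vx$ has a continuous density. Approximation in $L^1$ gives the general case.
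\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:BM}--\ref{cor:dense}]
By Newton's identities, for all weights and $1\le k\le d$,
\begin{equation}\label{eq:newton}
\int_{\Tor}|S_{\va,d}(\vx;N)|^{2k}\,d\vx\le k!\,\|\va\|^{2k}.
\end{equation}
Theorem~\ref{thm:clt} for the weights $\phi(n/N)a_n$, with $\phi$ a complex step function, gives the finite-dimensional distributions in Corollary~\ref{cor:BM}. Kolmogorov's criterion and~\eqref{eq:newton} with $k=2$ give tightness for Lebesgue measure, and hence for any absolutely continuous measure. The case $k=d$ gives the uniform integrability needed for Corollary~\ref{cor:mom}. If Corollary~\ref{cor:dense} failed, then on a set of positive measure the normalised sums would avoid a fixed disc for all $N\ge N_0$ in the given set. This contradicts Theorem~\ref{thm:clt} for the uniform measure on that set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
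Consider the empirical process
$$
\Psi_N(y)=N^{-1/2}\left(\#\{n\le N:~\{f(n)\}\le y\}-yN\right),\qquad0\le y\le1.
$$
For a real $\varphi\in L^2(\R/\Z)$ of mean zero, the sum $N^{-1/2}\sum_n\varphi(f(n))$ has variance $\|\varphi\|_{L^2}^2$. By Lemma~\ref{lem:transfer} and approximation by trigonometric polynomials, it is asymptotically normal. So the finite-dimensional distributions of $\Psi_N$ converge to those of the Brownian bridge. For $y_1\le y_2\le y_3$ the classical bound
$$
\E|\Psi_N(y_2)-\Psi_N(y_1)|^2|\Psi_N(y_3)-\Psi_N(y_2)|^2\le6(y_3-y_1)^2
$$
for independent samples involves only four samples at a time, so it holds here. Hence $\Psi_N$ converges to the Brownian bridge in the Skorokhod space, see~\cite[Theorems~13.5 and~14.3]{Bil}.

The discrepancy does not change when all points are rotated by $x_0$. Thus $N^{-1/2}D_d(\vx;N)=\sup\Psi_N-\inf\Psi_N$ almost surely. The limit law is therefore that of the range of the Brownian bridge, which is given by the stated series, see Kuiper~\cite{Kui}.
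\end{proof}

\end{document}
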